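\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{defn}{Definition}
\def\endproof{$\triangle$}
\def\P{{\mathbb P}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\A{{\mathbb A}}
\def\F{{\mathbb F}}
\def\Laz{{\mathbb L}}
\def\oo{{\mathfrak o}}
\def\rk{\operatorname{rk}}
\begin{document}
\title{A Quadratic Stable Range for\\ Chow Groups of Quadric Bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction} \label{s.intro}
In this paper we compute the integral Chow groups of low codimension
of an arbitrary smooth quadric over a field of characteristic $0$. If
$Q$ is the quadric of a nondegenerate form in $N$ variables and $h$ is
the hyperplane class, we prove (Theorem \ref{t.quadric}) that
$$A^pQ=\Z\cdot h^p \qquad\mbox{whenever}\qquad N\geq 52p^2 .$$
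Karpenko's stabilization conjecture \cite[Conjecture 0.1]{K1} predicts
that $A^pQ$ is torsion free once $N$ exceeds some function of $p$. Our
result says that in characteristic $0$ a quadratic function is enough.
The cases $p\leq 4$ of the conjecture are due to Karpenko (see
\cite{K1}, \cite{K2}). Sechin and Semenov \cite{S-S} showed that there
is no torsion in codimension $p<2^m$ if the form lies in the power
$I^{m+2}$ of the fundamental ideal of the Witt ring. Some bound on $N$
is needed: if $p\geq2$ is a power of $2$, the quadric of an anisotropic
Pfister form in $4p$ variables has torsion in $A^p$ (see \cite{S-S}).

Our starting point is the work of Edidin and Graham \cite{E-G} on the
quadric bundle $Q\rightarrow X$ of a vector bundle $V$ with quadratic
form. They present the ring $A^*Q$ with integer coefficients when $V$
has a maximal isotropic subbundle. For bundles which are only \'etale
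locally trivial they invert $2$, and by an example of Totaro their
Euler class need not be integral. We show (Theorem \ref{t.bundle})
that for every $V$ of rank at least $52p^2$ the group $A^pQ$ is
generated, integrally, by powers of $h$ and classes from $X$. In
particular, a cohomology class of degree $2p$ which is not algebraic
on $X$ cannot become algebraic on $Q$.

The method also applies to equations of higher degree. For a smooth
complete intersection $X\subset\P^{N-1}$ of fixed multidegree, over any
field of characteristic $0$, we prove (Theorem \ref{t.ci}) that
$A^pX=\Z\cdot h^p$ as soon as $N$ exceeds a polynomial in $p$. With
rational coefficients, results of this kind go back to Paranjape
\cite{P} and to Esnault, Levine and Viehweg \cite{E-L-V}.

As in \cite{E-G}, we pull back to a variety $Z$ over which the form
has a large isotropic subspace, and then descend. For an anisotropic
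form every zero-cycle on $Z$ has even degree, so pushing forward in
Chow groups loses all information mod $2$. In algebraic cobordism we
can arrange that $Z$ has odd genus, but pushing forward then lowers
codimension by $\dim Z$, which is much more than the isotropic subspace
gains. The main point of the paper is that this loss can be made up by
first applying the operation attached to an isogeny of a Lubin--Tate
formal group. This operation makes classes of high codimension
$2$-adically small, and the descent comes down to an inequality
between valuations (Theorem \ref{t.descent}).

Section \ref{s.prelim} collects the facts about cobordism that we
need. The descent theorem is proved in Section \ref{s.descent}, and
the varieties $Z$ are constructed in Section \ref{s.linear}. Section
\ref{s.quadric} treats quadrics and quadric bundles, and Section
\ref{s.ci} treats complete intersections.

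{\bf Sources.} We rely on Vishik's classification of unstable
operations \cite{V2}, which requires characteristic $0$. The idea of
combining an operation in cobordism with pushforward along a quadric
is also Vishik's; he used it in \cite{V1} to study rationality of
cycles. Morava $K$-theories were applied to torsion on quadrics in
\cite{S-S}. The link between isogenies and power operations is due, in
topology, to Ando \cite{A}. The induction on degree in Section
\ref{s.ci} uses the projection from a linear subspace familiar from
the unirationality theorems of Morin and Predonzan, and the notion of
rank used there is modeled on Birch's.

\section{Preliminaries} \label{s.prelim}
The ground field $k$ has characteristic $0$. Schemes are of finite
type over $k$, and smooth varieties are quasi-projective. For an
equidimensional scheme $X$ we write $A^jX$ for the group of cycles of
codimension $j$ modulo rational equivalence \cite{Fulton}. The points
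of $\P(V)$ are lines in $V$.

\medskip

{\bf Fibrations} We say that a geometrically integral variety $Y$ is
{\em $w$-trivial} over a field $K\supset k$ if $A^j(Y_K)=0$ for
$0<j<w$. The next lemma is the usual Noetherian induction (compare
\cite[Lemma 4]{E-G}).

\begin{lemma} \label{l.fiber}
Let $f:Y\rightarrow X$ be flat of constant relative dimension, with
$X$ equidimensional, and let $h$ be the first Chern class of a line
bundle on $Y$. Suppose that $A^j(Y_x)$ is generated by $h^j\cap[Y_x]$
for every point $x\in X$ and every $j<w$. Then for $j<w$ every class
in $A^jY$ has the form $\sum_i h^i\cap f^*\alpha_i$ with
$\alpha_i\in A^{j-i}X$.

In particular, if every nonempty fiber is $w$-trivial over its residue
field, then $f^*:A^jX\rightarrow A^jY$ is onto for $j<w$.
\end{lemma}
Proof: Let $S\subset Y$ be a subvariety of codimension $j<w$. Let $X'$
be the closure of $f(S)$, with generic point $x$ and codimension $m$.
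Then $S_x$ has codimension $j-m$ in $Y_x$. So for some integer $n$ the
class $[S]-nh^{j-m}\cap f^*[X']$ on $f^{-1}(X')$ vanishes on $Y_x$,
and it is represented by a cycle lying over a proper closed subset of
$X'$. Now use induction on $\dim X'$. For the last statement take the
trivial line bundle. \endproof

\medskip

{\bf Algebraic cobordism} Let $\Omega^*$ be the theory of Levine and
Morel \cite{L-M}. Its coefficient ring is the Lazard ring $\Laz$,
graded in degrees $\leq0$. For smooth $X$ we have $\Omega^cX=0$ if
$c>\dim X$, and
$$\Omega^*X/\Laz^{<0}\,\Omega^*X=A^*X .$$
Let $\Omega^{(w)}X$ be the $\Laz$-submodule generated by the groups
$\Omega^cX$ with $c\geq w$. An element of $\Omega^jX$ which maps to
zero in $A^jX$ lies in $\Omega^{(j+1)}X$. In particular
$\Omega^{(j)}X=\Omega^*X$ for $j\leq0$.

\begin{lemma} \label{l.lift}
Let $f:Y\rightarrow X$ be a map of smooth varieties such that
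$f^*:A^jX\rightarrow A^jY$ is onto for $j<w$. Then
$\Omega^{(j)}Y=f^*\Omega^{(j)}X+\Omega^{(w)}Y$ for $0\leq j\leq w$.
\end{lemma}
Proof: For $j<w$ we have $\Omega^jY\subset
f^*\Omega^jX+\Omega^{(j+1)}Y$. Use descending induction on $j$.
\endproof

\medskip

A formal group law $F$ over a ring $R$ is classified by a map
$\Laz\rightarrow R$, written $\lambda\mapsto\lambda_F$. It defines an
oriented cohomology theory $\Omega_F=\Omega^*\otimes_\Laz R$. For the
additive law, $\Omega_F=A^*\otimes R$. The {\em genus} of a smooth
projective variety $Z$ is $[Z]_F\in R$, the pushforward of $1$ to a
point. For $s\in R$ the rescaled law $s^{-1}F(sx,sy)$ is defined over
$R$, and its classifying map sends $\lambda\in\Laz^{-m}$ to
$s^m\lambda_F$.

\medskip

{\bf Operations} A homomorphism $\gamma:F\rightarrow F'$ of formal
group laws over $R$ is a series $\gamma\in xR[[x]]$ with
$\gamma(F(x,y))=F'(\gamma(x),\gamma(y))$. Its linear coefficient need
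not be a unit. We use two theorems of Vishik
\cite[Theorems 6.9 and 5.1]{V2}.

\begin{enumerate}
\item[(V1)] For each such $\gamma$ there is a unique system of
$R$-algebra homomorphisms
$\gamma^\sharp:\Omega_{F'}X\rightarrow\Omega_FX$, for $X$ smooth, which
commutes with pullbacks and satisfies $\gamma^\sharp c_1(L)=\gamma(c_1(L))$
for all line bundles $L$.
\item[(V2)] An additive operation $\Omega^c\rightarrow\Omega_F$ which
commutes with pullbacks, and which vanishes on all products of
projective spaces, is zero.
\end{enumerate}
(In \cite{V2} the theories are graded. To pass to that setting, adjoin
to $R$ a unit of degree $-1$ and rescale by it.) By uniqueness,
$(\gamma\circ\delta)^\sharp=\delta^\sharp\gamma^\sharp$. We also write
$\gamma^\sharp$ for the composite
$\Omega^*\rightarrow\Omega_{F'}\rightarrow\Omega_F$.

\begin{lemma} \label{l.op}
Let $\gamma:F\rightarrow F'$ be a homomorphism over $R$ and let $X$ be
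smooth.

$(a)$ If $R$ is a domain and $s\neq0$ divides every coefficient of
$\gamma$, then $\gamma^\sharp(\Omega^{(w)}X)\subset s^w\Omega_FX$ for
all $w\geq0$.

$(b)$ Suppose that $F$ is additive and $\gamma(x)=ax+\cdots$. Then the
component of $\gamma^\sharp$ in $A^pX\otimes R$ vanishes on
$\Omega^{(p+1)}X$, and on $\Omega^pX$ it is $a^p$ times the natural
map.
\end{lemma}
Proof: On a product of projective spaces, $\Omega^c$ is spanned by the
elements $\lambda x^I$, where $x^I$ is a monomial in the hyperplane
classes, $|I|\geq c$, and $\lambda\in\Laz^{c-|I|}$. We have
$\gamma^\sharp(\lambda x^I)=\lambda_{F'}\gamma(x)^I$.

(a) The series $\gamma_0=\gamma/s$ is a homomorphism from $F$ to
$s^{-1}F'(sx,sy)$, and
$$s^c\gamma_0^\sharp(\lambda x^I)
=s^c\cdot s^{|I|-c}\lambda_{F'}\gamma_0(x)^I=\gamma^\sharp(\lambda x^I).$$
By (V2), $\gamma^\sharp=s^c\gamma_0^\sharp$ on $\Omega^cX$ for every
$c\geq0$ and every $X$. Since $\gamma^\sharp$ is multiplicative, (a)
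follows.

(b) The codimension $p$ part of $\lambda_{F'}\gamma(x)^I$ is zero if
$|I|>p$. If $|I|=c=p$, then $\lambda\in\Z$ and this part is
$a^p\lambda x^I$. Apply (V2) for each $c\geq p$. \endproof

\medskip

{\bf Lubin--Tate groups} Let $\ell$ be a prime and $r=\ell^n$ with
$n\geq1$. Let $F_r$ be the formal group law with logarithm
$$\log(x)=\sum_{i\geq0}\ell^{-i}x^{r^i}.$$
It is defined over $\Z_{(\ell)}$, and its $\ell$-series satisfies
$[\ell](x)\equiv x^r \pmod \ell$ \cite{H}. Thus it is a Lubin--Tate
group for the unramified extension of $\Q_\ell$ of degree $n$.

Let $\oo$ be the ring of integers of $\overline{\Q}_\ell$, with
valuation $v$. The maximal ideal of $\oo$ is a group under $F_r$. By
\cite{L-T}, its $\ell^T$-torsion subgroup is isomorphic to
$(\Z/\ell^T)^n$, and a point of exact order $\ell^j$, $j\geq1$, has
valuation $v(\ell)/(r^{j-1}(r-1))$. If $\Gamma$ is a finite subgroup,
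then by a theorem of Lubin \cite{L} the series
$$\varphi_\Gamma(x)=\prod_{y\in\Gamma}F_r(x,y)$$
is a homomorphism from $F_r$ to a formal group law over $\oo$.

Let $\beta$ be a point of order $\ell$, so that
$v(\beta)=v(\ell)/(r-1)$. Since $(r^i-1)/(r-1)\geq i$, the series
$\beta^{-1}\log(\beta x)=x+\cdots$ has coefficients in $\oo$. So does
its inverse. Therefore, if $\exp$ is the inverse of $\log$,
\begin{equation} \label{e.exp}
\exp(\beta x)=\beta x+\cdots\ \in\ \beta\,\oo[[x]].
\end{equation}
This series is a homomorphism from the additive law to $F_r$.

\begin{defn}
A smooth projective variety $Z$ has {\em unit $r$-genus} if
$[Z]_{F_r}$ is a unit in $\Z_{(\ell)}$.
\end{defn}

\section{Descent along Varieties of Unit Genus} \label{s.descent}
This section is devoted to the following vanishing criterion, on which
the rest of the paper depends.

\begin{thm} \label{t.descent}
Let $\ell$ be a prime and $r>1$ a power of $\ell$. Let $Y$ be a smooth
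geometrically irreducible variety, and let $Z$ be an irreducible smooth
projective variety of unit $r$-genus. Assume that $Y$ is $w$-trivial
over $k(z)$ for every point $z\in Z$. Choose an integer $T\geq1$ and a
power $M$ of $\ell$ with $1\leq M\leq r$, and set
$$\Theta=r^{T-1}+\sum_{j=1}^{T}(M^j-M^{j-1})\,r^{T-j}.$$
If $p\geq1$ and
\begin{equation} \label{e.ineq}
\dim Z+p\,\Theta<\min\left(r^{T-1}(r-1),\ wM^T\right),
\end{equation}
then $A^pY=\ell A^pY$.
\end{thm}
Proof: Write $F=F_r$, and normalize $v$ so that
$v(\ell)=r^{T-1}(r-1)$. For $1\leq j\leq T$, a point of $F$ of exact
order $\ell^j$ then has valuation $r^{T-j}$. Choose points $t$ and
$\beta$ of exact orders $\ell^T$ and $\ell$, so that $v(t)=1$. Write
$M=\ell^m$ and choose a subgroup $\Gamma\simeq(\Z/\ell^T)^m$ of torsion
points. It has order $M^T$, and it has $M^j-M^{j-1}$ points of exact
order $\ell^j$.

Let $F'$ be the target of $\varphi_\Gamma$, and put
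$$G(x,y)=t^{-1}F(tx,ty),\qquad \gamma(x)=\varphi_\Gamma(tx),\qquad
\delta(x)=t^{-1}\exp(\beta x).$$
Then $\gamma:G\rightarrow F'$ is a homomorphism over $\oo$. Since $t$
divides $\beta$, (\ref{e.exp}) shows that $\delta$ is a homomorphism
over $\oo$ from the additive law to $G$. We record three valuations.

\begin{enumerate}
\item[(i)] We have $[Z]_G=t^{\dim Z}[Z]_F$, so $v([Z]_G)=\dim Z$.
\item[(ii)] Every $y\in\Gamma$ is divisible by $t$, and hence so is the
series $F(tx,y)$. Thus all coefficients of $\gamma$ are divisible by
$s=t^{M^T}$, and $v(s)=M^T$.
\item[(iii)] The linear coefficient of $\gamma\circ\delta$ is
$a=\beta\prod_{y\in\Gamma,\,y\neq0}y$, so $v(a)=\Theta$.
\end{enumerate}

Let $\alpha\in A^pY$, and lift it to $\tilde\alpha\in\Omega^pY$. Let
$\pi_Y$ and $\pi_Z$ be the projections of $Y\times Z$. The fibers of
$\pi_Z$ are $w$-trivial, so by Lemmas \ref{l.fiber} and \ref{l.lift}
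we can write
$$\pi_Y^*\tilde\alpha=\pi_Z^*\zeta+\eta,\qquad
\zeta\in\Omega^*Z,\quad \eta\in\Omega^{(w)}(Y\times Z).$$
Apply $\gamma^\sharp$. By (ii) and Lemma \ref{l.op}(a),
$$\pi_Y^*\gamma^\sharp\tilde\alpha\equiv\pi_Z^*\gamma^\sharp\zeta
\pmod{s^w\,\Omega_G(Y\times Z)}.$$
Next push forward along $\pi_Y$ in the theory $\Omega_G$. By the
projection formula the left side becomes
$[Z]_G\,\gamma^\sharp\tilde\alpha$. By base change the right side
becomes a constant $b\in\oo$, namely the pushforward of
$\gamma^\sharp\zeta$ to a point. Hence
$$[Z]_G\,\gamma^\sharp\tilde\alpha\equiv b \pmod{s^w\,\Omega_GY}.$$
Finally, apply the $\oo$-linear map
$\delta^\sharp:\Omega_GY\rightarrow A^*Y\otimes\oo$ and take the
component of codimension $p$. The constant disappears because $p\geq1$.
Lemma \ref{l.op}(b), applied to $\gamma\circ\delta$, gives
$$[Z]_G\,a^p\,\alpha\ \in\ s^w(A^pY\otimes\oo).$$

Suppose that $\alpha\notin\ell A^pY$. Then some homomorphism
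$A^pY\rightarrow\Z/\ell$ sends $\alpha$ to $1$. Tensoring it with $\oo$
shows that $[Z]_G\,a^p$ lies in the ideal $(\ell,s^w)$. By (i), (ii)
and (iii), this contradicts (\ref{e.ineq}). \endproof

\section{Varieties of Linear Subspaces} \label{s.linear}
Here we construct the varieties $Z$ to which Theorem \ref{t.descent}
will be applied. Let $f_1,\ldots,f_c$ be forms of positive degrees
$d_1,\ldots,d_c$ on a vector space $V$ of dimension $N$. Fix $i\geq1$,
and let $\Phi\subset Gr(i,V)$ be the scheme of $i$-dimensional
subspaces on which all the $f_j$ vanish. We make no assumption about
its dimension or singularities.

Fix a prime $\ell$ and a power $r>1$ of $\ell$. Write each nonzero
multi-index $a=(a_1,\ldots,a_i)$ as $\ell^{\nu(a)}a'$, where $a'$ is not
divisible by $\ell$, and define
$$P=\prod_{j=1}^{c}\ \prod_{|a|=d_j}
(a'_1x_1+\cdots+a'_ix_i)^{r^{\nu(a)}}\ \in\ \F_\ell[x_1,\ldots,x_i].$$
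This is a nonzero homogeneous symmetric polynomial. Let
$e=\sum_j\binom{i+d_j-1}{d_j}$ be the number of pairs $(j,a)$ in the
product.

\begin{prop} \label{p.linear}
If $P$ has degree at most $N-i$ in the variable $x_1$, then there is a
map $Z\rightarrow\Phi$, where $Z$ is an irreducible smooth projective
variety of unit $r$-genus and of dimension $\deg P-e$.
\end{prop}
Proof: Let $S$ be the tautological subbundle on $Gr=Gr(i,V)$. Then
$\Phi$ is the zero scheme of a section of the rank $e$ bundle
$E=\bigoplus_j\mbox{Sym}^{d_j}S^*$.

By hypothesis, $P$ is a linear combination of Schur polynomials
$s_\lambda$ with $\lambda_1\leq N-i$. Choose a $\lambda$ whose
coefficient $u\in\F_\ell$ is nonzero, and let $\mu$ be the
complementary partition in the $i\times(N-i)$ rectangle. Consider
$$\xi=c_e(E)\,s_\mu(S^*)\in\Omega^*(Gr),$$
where $s_\mu(S^*)$ is the Schur polynomial in the Chern roots of $S^*$
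in cobordism. This class has dimension $|\lambda|-e=\deg P-e$.

We compute the pushforward of $\xi$ to a point in the theory given by
$F_r$ mod $\ell$. If $x_1,\ldots,x_i$ are the Chern roots of $S^*$,
those of $E$ are the formal sums $[a_1](x_1)+_{F_r}\cdots+_{F_r}[a_i](x_i)$.
Since $[\ell](x)=x^r$ in this theory, such a sum has lowest term
$(a'_1x_1+\cdots+a'_ix_i)^{r^{\nu(a)}}$. So $\xi$ is $Ps_\mu$ plus
terms of degree greater than $\dim Gr$ in the Chern classes of $S^*$,
and the latter vanish. The polynomial $Ps_\mu$ has degree $\dim Gr$, so
its pushforward is the degree of the corresponding zero-cycle. By
duality of Schubert classes this is $u$.

On the other hand, $c_e(E)$ vanishes on $Gr-\Phi$, where $E$ has a
nowhere zero section. By the localization sequence
\cite[Theorem 3.2.7]{L-M}, $\xi$ comes from $\Omega_*(\Phi)$. It is
therefore an integer combination of classes $[Z\rightarrow\Phi]$, with
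$Z$ irreducible, smooth and projective of dimension $\deg P-e$. As
$u\neq0$, one of these varieties has unit $r$-genus. \endproof

\section{Chow Groups of Quadrics and Quadric Bundles} \label{s.quadric}
Quadratic forms in this section are nondegenerate. They are not
assumed to have any isotropic vectors, and bundles are not assumed to
be locally trivial in the Zariski topology.

\paragraph{Quadrics over a field}
\begin{thm} \label{t.quadric}
Let $Q$ be the projective quadric of a quadratic form $q$ in $N$
variables over a field of characteristic $0$. If $p\geq1$ and
$N\geq52p^2$, then $A^pQ$ is infinite cyclic, generated by $h^p$.
\end{thm}
Proof: Let $Y$ be the variety of nonzero isotropic vectors. It is the
complement of the zero section in ${\cal O}_Q(-1)$, so
$A^jY=A^jQ/hA^{j-1}Q$. The class $h^p$ has infinite order, and the
hypothesis for $p$ implies the hypothesis for all smaller $p$. It is
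therefore enough to prove that $A^pY=0$.

\begin{lemma} \label{l.witt}
If $N>2w$ and $q$ has an isotropic subspace of dimension $w$ over a
field $K$, then $Y$ is $w$-trivial over $K$.
\end{lemma}
Proof of Lemma \ref{l.witt}: Over $K$ we can write
$q=x_1y_1+\cdots+x_wy_w+q'(z)$ with $q'\neq0$. The locus
$x_1=\cdots=x_w=0$ has codimension $w$ in $Y_K$. Its complement is a
bundle of affine spaces over $\A^w-0$. Apply Lemma \ref{l.fiber}.
\endproof

\medskip

Let $M$ be the power of $2$ with $4(p+1)\leq M<8(p+1)$. It is a
multiple of $8$, so $M\leq8p$. Set
$$\ell=2,\qquad T=2,\qquad r=M^2/2,\qquad w=p(M+2).$$
Then $M\leq r$, and
$$2w+r\leq 2p(8p+2)+32p^2\leq52p^2\leq N.$$

We apply Proposition \ref{p.linear} to $q$, with $i=w$. Here
$$P=\prod_{j}x_j^{\,r}\prod_{j<j'}(x_j+x_{j'}),$$
which has degree $r+w-1\leq N-w$ in $x_1$. We obtain a variety $Z$ of
unit $r$-genus and dimension $w(r-1)$, such that $q$ has an isotropic
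subspace of dimension $w$ over each residue field of $Z$. By Lemma
\ref{l.witt}, $Y$ is $w$-trivial over all these fields.

Now we check (\ref{e.ineq}). We have
$\Theta=Mr+M^2-M=(M+2)r-M$, so
$$\dim Z+p\,\Theta=w(r-1)+wr-pM<2wr=wM^2.$$
Moreover $p\leq M/4-1$, so $2w\leq(M/2-2)(M+2)=r-M-4$, and hence
$2wr<r(r-1)$. Thus Theorem \ref{t.descent} applies, and $A^pY=2A^pY$.

Finally, $q$ acquires an isotropic subspace of dimension $w$ over a
tower of quadratic extensions of $k$. Since $p<w$, Lemma \ref{l.witt}
and a transfer argument show that $A^pY$ is killed by a power of $2$.
Being $2$-divisible, it is zero. \endproof

\medskip

{\bf Remark.} The order of growth can be read off from
(\ref{e.ineq}). Each isotropic dimension contributes about $r$ to
$\dim Z$ and $M^2$ to $wM^2$, so $M^2$ must be at least about $r$. The
term $p\,\Theta$ is about $pMr$ and must be less than $r^2$. These two
conditions force $M$ to be at least of order $p$, and $r$ at least of
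order $p^2$. We have not tried to optimize the constant $52$.

\paragraph{Quadric bundles}
Let $V\rightarrow X$ be a vector bundle of rank $N$ with a quadratic
form. Let $\rho:Q\rightarrow X$ be its quadric bundle and
$\iota:Q\hookrightarrow\P(V)$ the inclusion.

\begin{thm} \label{t.bundle}
Assume that $X$ is equidimensional, $p\geq1$ and $N\geq52p^2$.

$(a)$ Every class in $A^pQ$ has the form
$\sum_{i=0}^ph^i\cap\rho^*\alpha_i$ with $\alpha_i\in A^{p-i}X$.

$(b)$ If $X$ is smooth, then $\iota^*:A^p\P(V)\rightarrow A^pQ$ is onto
and its kernel is killed by $2$. It is an isomorphism if $A^jX$ has no
$2$-torsion for $j\leq p$.

$(c)$ If $X$ is smooth and $N\geq52(3p+1)^2$, then $\iota^*$ induces an
isomorphism
$$\bigoplus_{i=0}^p\,(A^{p-i}X/2)\,h^i\ \simeq\ A^pQ/2 .$$
\end{thm}
Proof: Part (a) follows from Lemma \ref{l.fiber} and from Theorem
\ref{t.quadric}, applied over the residue fields of $X$. It gives the
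surjectivity in (b) and (c). For the rest of (b), note that
$\iota_*\iota^*\alpha=2h\alpha$, and that multiplication by $h$ is
injective on $A^p\P(V)=\bigoplus_ih^iA^{p-i}X$ because $p<N-1$.

Since $\iota^*$ is onto, (c) will follow if every $\alpha\in A^p\P(V)$
with $\iota^*\alpha=0$ is divisible by $2$. Let $r$ be a power of $2$
with $p+2\leq r\leq2p+2$, and put $w=p+r$. By (a), $\iota^*$ is onto in
all codimensions less than $w$. A lift of $\alpha$ to $\Omega^p\P(V)$
restricts to an element of $\Omega^{(p+1)}Q$. By Lemma \ref{l.lift}, we
may change the lift by an element of $\Omega^{(p+1)}\P(V)$ to get a
class $\tilde\alpha$ with $\iota^*\tilde\alpha\in\Omega^{(w)}Q$.

Let $K$ be the theory defined by $F_r$ over $R=\oo/2\oo$, and let
$K^{(j)}$ be the $R$-span of the image of $\Omega^{(j)}$. Put
$H=c_1({\cal O}(1))\in K(\P(V))$. By the projective bundle theorem,
$$K^{(j)}\P(V)=\bigoplus_{i=0}^{N-1}H^iK^{(j-i)}X .$$
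In this theory $\iota_*1=c_1({\cal O}(2))=H^r$. Hence
$H^r\tilde\alpha=\iota_*\iota^*\tilde\alpha$ lies in $K^{(w+1)}\P(V)$.
Write $\tilde\alpha=\sum H^ig_i$ with $g_i\in K(X)$. The terms
$H^{i+r}g_i$ with $i>p$ lie in $K^{(w+1)}\P(V)$ automatically, and the
others have $i+r\leq w<N$. So $g_i\in K^{(p+1-i)}X$ for all $i$; that
is, $\tilde\alpha\in K^{(p+1)}\P(V)$.

Now apply the operation attached to the homomorphism (\ref{e.exp}),
reduced mod $2$. By Lemma \ref{l.op}(b), $\beta^p\alpha=0$ in
$A^p\P(V)\otimes R$. But $\beta^p\neq0$ in $R$, since $p<r-1$.
Therefore $\alpha$ is divisible by $2$. \endproof

\medskip

{\bf Remark.} The argument does not decide whether $\iota^*$ is
injective with integer coefficients when $A^*X$ has $2$-torsion.

\medskip

Let $Fl_m(V)\rightarrow X$ be the bundle of isotropic flags of length
$m$. As in \cite[Section 6]{E-G}, it is a tower of quadric bundles,
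attached to forms of ranks $N,N-2,\ldots,N-2m+2$. Let
$h_1,\ldots,h_m$ be their hyperplane classes.

\begin{cor}
Let $X$ be smooth and suppose that $N-2m+2\geq52p^2$, where $p\geq1$.

$(a)$ Every class in $A^pFl_m(V)$ is a polynomial in $h_1,\ldots,h_m$
with coefficients in $A^*X$.

$(b)$ If $k={\mathbb C}$, then a class $u\in H^{2p}(X;\Z)$ is algebraic
if and only if its pullback to $Fl_m(V)$ is algebraic.
\end{cor}
Proof: By induction we may take $m=1$. Then (a) is Theorem
\ref{t.bundle}(a). If $\rho^*u$ is algebraic, it is the class of a
cycle $\sum h^i\rho^*\alpha_i$. The fibers of $\P(V)$ and of $Q$ have
the same cohomology in degrees less than $N-2$, so
$H^{2p}(\P(V);\Z)\rightarrow H^{2p}(Q;\Z)$ is injective. Comparing
coefficients of $h^0$ on $\P(V)$, we find that $u$ is the class of
$\alpha_0$. The converse is clear. \endproof

\section{Chow Groups of Complete Intersections} \label{s.ci}
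Let $f=(f_1,\ldots,f_c)$ be forms of positive degrees
$d=(d_1,\ldots,d_c)$ on a vector space $V$ of dimension $N$, and let
$C(f)\subset V$ be their zero scheme. Let $\Sigma(f)$ consist of the
origin and the points of $C(f)$ where $df_1,\ldots,df_c$ are linearly
dependent. Put
$$Y(f)=C(f)-\Sigma(f),\qquad \rk f=N-\dim\Sigma(f).$$
If $\rk f\geq c+2$, then $C(f)$ is a complete intersection which is
smooth in codimension $1$. It is then a normal cone, so $Y(f)$ is
smooth and geometrically irreducible of dimension $N-c$.

\begin{thm} \label{t.ci}
For each $d$ there is a function $N_d(w)\geq w+c+2$, bounded above by a
polynomial in $w$, with the following properties over every field $k$
of characteristic $0$.

$(a)$ If $f$ has degrees $d$ and $\rk f\geq N_d(w)$, then $Y(f)$ is
$w$-trivial over $k$.

$(b)$ If $X\subset\P^{N-1}$ is a smooth complete intersection of
multidegree $d$ and $N\geq N_d(p+1)$, then $A^pX$ is infinite cyclic,
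generated by $h^p$.
\end{thm}
Proof: In (b) we have $\rk f=N$ and $A^jY(f)=A^jX/hA^{j-1}X$, so (b)
follows from (a). We prove (a) by induction on $\sum d_j$. If $c=0$,
then $Y(f)=V-0$ and there is nothing to prove. If $d_1=1$ and
$\rk f\geq c+2$, then $f_1\neq0$. Restricting the other forms to
$\ker f_1$ does not change $Y(f)$ and lowers the rank by one. So we may
assume that $c\geq1$, that all $d_j\geq2$, and that the theorem holds
for $d'=(d_1-1,\ldots,d_c-1)$. Write $Y=Y(f)$.

The next lemma takes the place of Lemma \ref{l.witt}.

\begin{lemma} \label{l.project}
Let $i=N_{d'}(w)+2(w+c)$ and assume that $\rk f\geq i+w+c$. Suppose
that over a field $K\supset k$ there is a subspace $\Lambda\subset V_K$
of dimension $i$ with $\Lambda-0\subset Y_K$. Then $Y$ is $w$-trivial
over $K$.
\end{lemma}
Proof of Lemma \ref{l.project}: We may assume that $K=k$. Write
$V=\Lambda\oplus W$. For $u\in W$ define forms $g^u$ on
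$\Lambda\times\A^1$ and $b^u$ on $\Lambda$, of degrees $d'$, by
$$f_j(y+zu)=z\,g_j^u(y,z),\qquad b_j^u(y)=g_j^u(y,0)=df_j(y)(u).$$
The cone $\Sigma(g^u)$ meets the hyperplane $z=0$ inside $\Sigma(b^u)$,
so $\dim\Sigma(g^u)\leq\dim\Sigma(b^u)+1$. Let $B\subset\P(W)$ be the
closed set of $[u]$ with $\dim\Sigma(b^u)\geq w+c$. We claim that $B$
has codimension at least $w+c$.

To prove the claim we work over $\overline{k}$. Let
$U=(\Lambda-0)\times(\A^c-0)$ and define
$$\psi:U\rightarrow W^*,\qquad
\psi(y,\lambda)=\sum_j\lambda_j\,df_j(y)|_W .$$
For $y\in\Lambda-0$ the $df_j(y)$ are independent and vanish on
$\Lambda$. So $\psi$ is nowhere zero, and the $df_j$ embed
$\bigoplus_j{\cal O}(1-d_j)$ as a subbundle of $W^*\otimes{\cal O}$ on
$\P(\Lambda)$. A nonzero $\xi\in W^*$ lies in this subbundle along a
closed subset of $\P(\Lambda)$, and gives a nowhere zero section there.
Since all $d_j\geq2$, that subset is finite. Hence the fibers of $\psi$
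have dimension at most $1$.

In characteristic $0$, the locus where $d\psi$ has rank $m$ has image
of dimension at most $m$, so this locus has dimension at most $m+1$.
It follows that
$$J=\{(y,\lambda,u)\in U\times W: u\mbox{ annihilates the image of }
d\psi_{(y,\lambda)}\}$$
has dimension at most $\dim W+1$. The condition defining $J$ says that
$b^u(y)=0$ and $\sum_j\lambda_j\,db_j^u(y)=0$. Thus $J$ maps onto
$\{(y,u):y\in\Sigma(b^u)-0\}$ with fibers of positive dimension, and
the latter set has dimension at most $\dim W$. This proves the claim.

Now let $\pi:Y-\Lambda\rightarrow\P(W)$ be the projection from
$\Lambda$. Its fiber over $[u]$ is an open subscheme of $C(g^u)$, and
$\pi$ is smooth exactly at the points which lie in $Y(g^u)$. If
$[u]\notin B$, then $\dim\Sigma(g^u)\leq w+c$, so
$\rk g^u\geq N_{d'}(w)$, and $Y(g^u)$ is $w$-trivial over the residue
field of $[u]$.

Let $Y^\circ\subset Y-\Lambda$ be the open set where $\pi$ is smooth
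and takes values outside $B$. Its complement in $Y$ is covered by
$\Lambda$, by $\pi^{-1}(B)$, and by the sets $\Sigma(g^u)$ with
$[u]\notin B$. These three pieces have dimensions at most
$$i,\qquad \dim B+i+1,\qquad (N-i-1)+(w+c),$$
and each of these numbers is at most $N-c-w$. Hence $A^jY=A^jY^\circ$
for $j<w$. By Lemma \ref{l.fiber}, $A^jY^\circ$ is generated by the
pullback of the $j$-th power of the hyperplane class of $\P(W)$. This
pullback is zero for $j>0$, because $\pi$ factors through $W-0$.
\endproof

\medskip

To complete the proof of the theorem, it is enough to show that for
each $p\geq1$ we have $A^pY=0$ once $\rk f$ exceeds a polynomially
bounded function of $p$.

Let $\Pi$ be the set of primes dividing $d_1\cdots d_c$, and let $T-1$
be the largest exponent of a prime in any of the $d_j$. For
$\ell\in\Pi$ let $q_\ell$ be the least power of $\ell$ with
$q_\ell\geq4Tp$. Set
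$$w=\max_{\ell\in\Pi}q_\ell^{\,T},\qquad i=N_{d'}(w)+2(w+c),\qquad
e=\sum_j\binom{i+d_j-1}{d_j}.$$
Let $r_\ell$ be the least power of $\ell$ with $r_\ell\geq q_\ell$ and
$r_\ell>2e+1$. All these numbers are bounded by polynomials in $p$, and
$w>p$. We show that $A^pY=0$ if
$$\rk f\ \geq\ 2i+e\max_{\ell\in\Pi}r_\ell^{\,T-1}.$$

Since $k$ is infinite, there is a subspace $V'\subset V$ of dimension
$\rk f$ which meets $\Sigma(f)$ only in the origin. Let $\Phi$ be the
scheme of $i$-dimensional subspaces of $V'$ on which $f$ vanishes. By
Lemma \ref{l.project}, $Y$ is $w$-trivial over every field over which
$\Phi$ has a point. We apply Proposition \ref{p.linear} to $f|_{V'}$,
one prime at a time.

Suppose first that $\ell\notin\Pi$. Then all $\nu(a)$ are zero, so
$\deg P=e$ and $\dim Z=0$. Thus $Z$ is the spectrum of a field
extension of degree prime to $\ell$, and by transfer this degree kills
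$A^pY$. It follows that $A^pY$ has finite exponent, and that all prime
factors of the exponent lie in $\Pi$.

Suppose now that $\ell\in\Pi$. Put $r=r_\ell$ and $M=r/q_\ell$. Here
$\nu(a)\leq T-1$, so $\deg P\leq er^{T-1}\leq\dim V'-i$, and the
proposition gives a variety $Z$ with
$$\dim Z\leq er^{T-1}<\tfrac12r^{T-1}(r-1).$$
Also $\Theta\leq TMr^{T-1}$, so
$$p\,\Theta\leq pTr^T/q_\ell\leq\tfrac14r^T\leq\tfrac12r^{T-1}(r-1).$$
Since $wM^T\geq r^T$, inequality (\ref{e.ineq}) holds, and Theorem
\ref{t.descent} gives $A^pY=\ell A^pY$.

Thus $A^pY$ is divisible by every prime factor of its exponent, so it
is zero. \endproof

\end{document}
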